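\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{gi}{General Inequality for $\delta_0$}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\II}{\mathrm{II}_1}

\begin{document}

\title{The exact range of the hyperfinite inequality for free entropy dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a finitely generated $\II$ factor with finite dimensional approximants. We prove that Jung's inequality
$\delta_0(X\cup Y\cup Z)\le\delta_0(X\cup Y)+\delta_0(X\cup Z)-\delta_0(X)$
holds for all generating sets $X$ of $N$ and all $Y,Z$ if and only if $N$ is strongly $1$-bounded. The main step is that every such factor which is not strongly $1$-bounded has generating sets of arbitrarily large free entropy dimension. We also treat algebras with center, and find the optimal correction term for an arbitrary $X$.
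\end{abstract}
\maketitle

In \cite{Jineq} Jung proved that Voiculescu's microstates free entropy dimension satisfies
\begin{equation}\label{jung}
\delta_0(X\cup Y\cup Z)\le\delta_0(X\cup Y)+\delta_0(X\cup Z)-\delta_0(X)
\end{equation}
when $X''$ is hyperfinite, and he showed by example that some hypothesis is needed. Brown, Dykema and Jung \cite{BDJ} obtained equality for amalgamated free products under a regularity assumption. In \cite{Jsb} Jung introduced the strongly $1$-bounded algebras and showed that all of their generating sets have $\delta_0\le1$. Hayes \cite{H} identified them as the algebras of finite $1$-bounded entropy. On the other side, OpenAI's isomorphism of the free group factors \cite{Oiso} shows that in those factors $\delta_0$ does depend on the generators; see also \cite{Ogen} and \cite{Sh}. To our knowledge it has remained open whether a factor whose generating sets all have $\delta_0\le 1$ must be strongly $1$-bounded. The gap between the two notions is discussed in the introduction of \cite{HJK}.

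We consider two questions about \eqref{jung}. First, what should replace the last term when $X$ is arbitrary? For a tracial von Neumann algebra $N$ put $\beta(N)=\sum_j\alpha_j^2/n_j^2$, where the sum runs over the direct summands $M_{n_j}(\mathbb C)$ of $N$ and $\alpha_j$ is the trace of the unit of the summand. We show that one always has
\[
\delta_0(X\cup Y\cup Z)\le\delta_0(X\cup Y)+\delta_0(X\cup Z)-\bigl(1-\beta(X'')\bigr).
\]
This is \eqref{jung} when $X''$ is hyperfinite, and the constant is optimal for every $X$ with finite dimensional approximants.

Second, for which algebras $X''$ is \eqref{jung} true as it stands? Assuming finite dimensional approximants, Theorem \ref{main} gives the complete answer: \emph{\eqref{jung} holds for all generating sets $X$ of $N$ and all $Y,Z$ if and only if every $\II$ factor which is a direct summand of $N$ is strongly $1$-bounded.} These are also exactly the algebras for which $\delta_0$ is independent of the generators. Most of the work goes into necessity, which is a converse to the theorem of \cite{Jsb}. It uses no freeness, and is independent of \cite{Oiso}, \cite{Ogen} and \cite{Sh}.

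There are five sections. The first fixes notation and lists the results we quote. The second extracts large families of irreducible microstates from infinite $1$-bounded entropy. The third uses them to approximate independent Gaussian matrices, and so produces tuples of full dimension. The fourth proves the inequality and the characterization. The fifth contains corollaries. For instance, outside the strongly $1$-bounded factors \eqref{jung} fails by arbitrarily large amounts even with $Y,Z\subset X''$. Also, given the generator theorem of \cite{Ogen}, the set of values of $\delta_0$ on the generating sets of a $\II$ factor with finite dimensional approximants is either $\{1\}$ or $[1,\infty)$.

\section{Preliminaries}

Von Neumann algebras carry a faithful normal tracial state $\varphi$, and inclusions preserve it. The letters $X,Y,Z,F$ stand for finite tuples of selfadjoint elements, and $\cup$ is concatenation. We write $M_k=M_k(\mathbb C)$, $U_k$ for its unitary group, $\tr$ for normalized traces, $|\cdot|_\infty$ for the operator norm, and $|(a_j)|_2^2=\sum\tr(a_j^*a_j)$, and likewise with $\varphi$. A Lipschitz function of one selfadjoint variable is $|\cdot|_2$-Lipschitz with the same constant.

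Let $\Gamma(X;m,k)$ be Voiculescu's microstate space $\Gamma_R(X;m,k,1/m)$, where $R$ is any number exceeding the norms of the elements under discussion. We say that $X$, or $X''$, \emph{has approximants} if for each $m$ this space is nonempty for some $k$, and hence for all large $k$. Let $K_\epsilon(S)$ be the least number of open $|\cdot|_2$-balls of radius $\epsilon$, with arbitrary centers, that cover $S$. By \cite{Jlem} and \cite[Section 2]{Jineq},
\[
\delta_0(X)=\limsup_{\epsilon\to0}\frac{\K_\epsilon(X)}{|\log\epsilon|},\qquad
\K_\epsilon(X)=\inf_m\limsup_{k\to\infty}k^{-2}\log K_\epsilon(\Gamma(X;m,k)).
\]
Define $K^{\orb}_\epsilon$ with $\epsilon$-neighborhoods of unitary conjugation orbits in place of balls, and let $h_\epsilon(X)$ be the resulting analogue of $\K_\epsilon(X)$. It is less than $\infty$ and nonincreasing in $\epsilon$. A $\II$ factor $X''$ is strongly $1$-bounded exactly when $\sup_\epsilon h_\epsilon(X)<\infty$ \cite[Proposition A.16]{H}; see \cite[Section 2]{HJK} for this formulation. We use the following facts.

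\begin{enumerate}
\item[(F1)] $\delta_0(X)$ depends only on the unital algebra generated by $X$, and $\delta_0(X)\le\#X$. If $Y\subset X''$, then $\delta_0(X)\le\delta_0(X\cup Y)$ \cite{V3,V98}.
\item[(F2)] If $X''$ is hyperfinite, then $\delta_0(X)=1-\beta(X'')$. Moreover, given $\epsilon>0$, for large $m$ any two elements of $\Gamma(X;m,k)$ are unitarily conjugate up to $\epsilon$ \cite{Jhyp}.
\item[(F3)] $\delta_0(X)\le1$ if $X''$ is a strongly $1$-bounded factor \cite[Corollary 3.5]{Jsb} or has diffuse center \cite[Corollary 4.6]{Jineq}.
\item[(F4)] There is a constant $C_0$ such that for $0<\epsilon\le1$ the $\epsilon$-covering numbers of $U_k$, for both $|\cdot|_2$ and $|\cdot|_\infty$, lie between $(C_0\epsilon)^{-k^2}$ and $(C_0/\epsilon)^{k^2}$ \cite{Sz}. Enlarging $C_0$, a set of $|\cdot|_2$-diameter $\epsilon$ has Haar measure at most $(C_0\epsilon)^{k^2}$.
\end{enumerate}

We write $I(\cdot\,;\cdot)$ for mutual information and use its standard properties \cite{CT}. A \emph{normalized Gaussian} in a real Euclidean space of dimension $D$ is a centered Gaussian vector $g$ with covariance $D^{-1}\cdot1$, so that $\E|g|^2=1$. If $V$ has density $f$ with respect to the law of $g$, put $\mathcal D(V)=\E\log f(V)$. Talagrand's inequality \cite{T} provides a coupling of $V$ and $g$ with
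\begin{equation}\label{tal}
\E|V-g|^2\le2\mathcal D(V)/D.
\end{equation}
Gross's logarithmic Sobolev inequality, and the resulting decay of entropy \cite[Chapter 5]{BGL}, state that for $g$ independent of $V$ and $0<t<1$,
\begin{equation}\label{lsi}
\mathcal D(V)\le\frac1{2D}\E|\nabla\log f(V)|^2,\qquad
\mathcal D\bigl(tV+\sqrt{1-t^2}\,g\bigr)\le t^2\mathcal D(V).
\end{equation}

\section{Irreducible Microstates}

In this section and the next, $N=X''$ is a $\II$ factor which is not strongly $1$-bounded, $q=\#X$, and $\omega$ is a free ultrafilter on $\mathbb N$. A sequence of increasingly accurate microstates for $X$ defines an embedding of $N$ into a tracial ultraproduct of matrix algebras. We call the embedding irreducible if its relative commutant is $\mathbb C$.

\begin{lemma}\label{irr}
For every $C>0$ there are $\epsilon>0$, integers $n_i\to\infty$, and finite sets $\Omega_i\subset\Gamma(X;i,n_i)$ with $\#\Omega_i\ge e^{Cn_i^2}$ such that:
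\begin{enumerate}
\item[(a)] the unitary orbits of distinct points of $\Omega_i$ are at distance at least $\epsilon$;
\item[(b)] every choice of points $\xi_i\in\Omega_i$, along any subsequence, defines an irreducible embedding.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h_\epsilon=h_\epsilon(X)$. This function is monotone and unbounded, so it has a continuity point $\epsilon$ with $h_\epsilon>C$. For $l\ge2$ let $B(l,m,k)$ consist of those $\xi\in\Gamma(X;m,k)$ for which there is a projection $p$ with $1/l\le\tr p\le1-1/l$ and $|[p,\xi]|_2<1/m$. We claim that for some $m_l$,
\begin{equation}\label{split}
\limsup_kk^{-2}\log K^{\orb}_\epsilon(B(l,m_l,k))<h_\epsilon.
\end{equation}
Put $\kappa=l^{-2}+(1-l^{-1})^2<1$. By continuity there are $\epsilon'<\epsilon$, $h'<h_\epsilon/\kappa$ and $m'$ such that $K^{\orb}_{\epsilon'}(\Gamma(X;m',k))\le e^{h'k^2}$ for large $k$. If $m_l$ is large, every $\xi\in B(l,m_l,k)$ is within $\epsilon-\epsilon'$ of $p\xi p\oplus p^\perp\xi p^\perp$, and both blocks lie in $\Gamma(X;m',\cdot)$. Indeed, if the last assertion failed for arbitrarily large $m_l$, an ultraproduct would contain a nonzero projection $p$ commuting with $N$ for which $\varphi(p\,\cdot)/\varphi(p)$ is a trace on $N$ other than $\varphi$. Covering the two blocks separately, for each possible rank of $p$, gives $K^{\orb}_\epsilon(B(l,m_l,k))\le ke^{\kappa h'k^2}$ for large $k$. This proves \eqref{split}.

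By \eqref{split}, for each $i$ there is $n_i\ge i$ such that the set
\[
\Gamma(X;i,n_i)\setminus\bigcup_{2\le l\le i}B(l,m_l,n_i)
\]
has $K_\epsilon^{\orb}\ge e^{Cn_i^2}$. Let $\Omega_i$ be a maximal subset of it satisfying (a). If (b) failed, we could lift a nontrivial projection from the relative commutant. This would give $\xi_i\in B(l,m_l,n_i)$ for a fixed $l$ and infinitely many $i$, a contradiction.
\end{proof}

Irreducibility turns separation into near orthogonality. For quantum expanders this principle appears in \cite{P}.

\begin{lemma}\label{orth}
Let $\Omega_i$ be as above and $\eta>0$. There are words $w_1,\dots,w_L$ in the unitaries $v_j=\exp(\sqrt{-1}\,x_j/R)$, $x_j\in X$, and their inverses such that, for all large $i$, all distinct $\xi,\xi'\in\Omega_i$ and all $u\in U_{n_i}$,
\[
\frac1L\sum_{l=1}^L\operatorname{Re}\tr\bigl(w_l(\xi)\,w_l(u\xi'u^*)^*\bigr)\le\eta.
\]
\end{lemma}

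\begin{proof}
For two tuples $\xi,\xi'$ define unitary operators $V_jb=v_j(\xi)bv_j(\xi')^*$, and put $\Phi=\frac12+\frac1{4q}\sum_j(V_j+V_j^*)$. Then $0\le\Phi\le1$, so $\langle\Phi^r1,1\rangle$ decreases with $r$. It is an average of the stated form, over a list of $(4q)^r$ words.

If no $r$ works, choose a violating pair for each $r$, with $i\to\infty$, and absorb $u$ into $\xi'$. We obtain irreducible embeddings $\pi,\pi'$ into one ultraproduct for which $\langle\Phi^r1,1\rangle\ge\eta$ for all $r$. The $L^2$-limit $b$ of the contractions $\Phi^r1$ is nonzero and fixed by $\Phi$, hence by each $V_j$. As the $v_j$ generate $N$, we get $\pi(a)b=b\pi'(a)$ for $a\in N$. So $b^*b$ and $bb^*$ are scalars, and $\pi,\pi'$ are unitarily conjugate. This contradicts Lemma \ref{irr}(a).
\end{proof}

\begin{definition}
A \emph{model} of a finitely generated $\II$ factor $P$ consists of finite probability spaces $\Omega_i$, integers $k_i\to\infty$, and an inclusion
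\[
P\subset\mathcal Q=\prod\nolimits_\omega L^\infty(\Omega_i,M_{k_i}).
\]
It is \emph{ergodic} if every element of $P'\cap\mathcal Q$ is represented by scalar valued functions.
\end{definition}

We identify elements of $P$ with bounded representing sequences of random matrices, chosen unitary for unitaries, and we usually omit the index $i$. Since $P$ is a factor, $\tr a\to\varphi(a)$ in probability along $\omega$ for $a\in P$. We write $\xi$ for the random point of $\Omega_i$, and regard $H=M_{k_i}$ as a real Euclidean space with norm $|\cdot|_2$ and dimension $D=2k_i^2$. For a sequence $V$ of random matrices, or of random operators on $H$, possibly defined on extensions of the $\Omega_i$, put $\|V\|_\omega^2=\lim_\omega\E|V|_2^2$.

The next lemma says that a limited amount of information about $\xi$ leaves some element unpredictable. It is essential that $L$ does not depend on $d$.

\begin{lemma}\label{unpred}
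Given $C,\eta>0$ there is $L$ with the following property. For every $d$, writing $N=M_d\otimes P$, there are an ergodic model of $P$ and a set $\mathcal Z\subset P$ of at most $Ld^2$ elements with $|z|_2=1$ such that, for any sequence $W$ of random variables,
\[
\lim_\omega I(\xi;W)/D\le Cd^2\quad\Longrightarrow\quad\|\E[z\mid W]\|_\omega\le\eta\ \text{ for some }z\in\mathcal Z.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{irr} with the constant $4C/\eta^2$ and Lemma \ref{orth} with $\eta^2/2$. Give $\Omega_i$ the uniform measure. Then $X\mapsto\xi$ defines a model $N\subset\mathcal Q$. By Lemma \ref{irr}(b), for each $\gamma>0$ there is $\kappa>0$ such that, for large $i$, all $\xi\in\Omega_i$ and all contractions $b$, the bound $|[b,\xi]|_2<\kappa$ implies $|b-\tr b|_2<\gamma$. Hence the model is ergodic.

Put $k_i=\lfloor n_i/d\rfloor$. Deleting fewer than $d$ rows and columns identifies $\mathcal Q$ with $M_d\otimes\prod_\omega L^\infty(\Omega_i,M_{k_i})$. Two unital copies of $M_d$ in a finite von Neumann algebra are unitarily conjugate. So, after replacing each point of $\Omega_i$ by a unitary conjugate, we may assume that the matrix units of $M_d\subset N$ are the standard ones. This gives an ergodic model of $P$. Let $\mathcal Z$ consist of the nonzero entries of the $w_l\in M_d\otimes P$, normalized in $|\cdot|_2$.

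Given $W$, let $\xi'$ be a conditionally independent copy of $\xi$. Fano's inequality and $\log\#\Omega_i\ge2Cd^2D/\eta^2$ give
\[
\lim_\omega\mathbb P(\xi=\xi')\le\lim_\omega\frac{I(\xi;W)+\log2}{\log\#\Omega_i}\le\frac{\eta^2}2.
\]
Therefore
\[
\frac1L\sum_l\|\E[w_l\mid W]\|_\omega^2=\lim_\omega\E\,\frac1L\sum_l\operatorname{Re}\tr\bigl(w_l(\xi)w_l(\xi')^*\bigr)\le\eta^2=\frac{\eta^2}L\sum_l|w_l|_2^2.
\]
Expanding both ends as sums over matrix entries produces the required $z$.
\end{proof}

We use ergodicity only through the following averaging property.

\begin{lemma}\label{avg}
In an ergodic model of $P$, let $A$ be a sequence of symmetric real linear operators on $H$, depending on $\xi$ and uniformly bounded, with $\|A\|_\omega\le1$. For every $J$ there are unitaries $a_\alpha,b_\alpha\in P$ such that the maps $O_\alpha x=a_\alpha xb_\alpha$ satisfy
\[
\Bigl\|\frac1J\sum_{\alpha=1}^JO_\alpha^*AO_\alpha-(\tr A)1\Bigr\|_\omega^2\le\frac2J.
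\]
\end{lemma}

\begin{proof}
Let $B$ be the element of least $\|\cdot\|_\omega$ in the closed convex hull of all such conjugates $O^*AO$. It is bounded, symmetric and fixed by these conjugations, and $\tr B=\tr A$ as random scalars. It suffices to show that $B=(\tr B)1$. For then some convex combination is within $J^{-1/2}$ of $(\tr A)1$, and the mean of $J$ independent samples from it has variance at most $1/J$ (Maurey's argument).

Since $B$ commutes with multiplication by $\sqrt{-1}$, we may represent it by selfadjoint elements of $M_k\otimes M_k^{op}$. It commutes with $P\otimes1$ and $1\otimes P^{op}$. We show that $B'=B-1\otimes(\tr\otimes\mathrm{id})(B)$ is zero. Together with the same statement for the other leg, this finishes the proof.

Rescale so that $|B'|_\infty\le1$, and suppose $\nu=\|B'\|_\omega^2>0$. Write $B'=\sum_eb_e\otimes e$, with $e$ running through a selfadjoint orthonormal basis. The $b_e$ are selfadjoint with trace zero, and $\sum b_e^2\le1$. For independent random signs, $b=\sum\pm b_e$ satisfies
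\[
\E_\pm|b|_2^2=|B'|_2^2,\qquad\E_\pm|[b,x]|_2^2=|[B',x\otimes1]|_2^2,\qquad\E_\pm\tr b^4\le3,
\]
the last because $|\tr(b_eb_fb_eb_f)|\le\tr(b_e^2b_f^2)$. Let $x$ run over a finite selfadjoint generating set of $P$. Choose $\gamma_i>0$ with $\lim_\omega\gamma_i=0$ and $\sum_x\E|[B',x\otimes1]|_2^2\le\gamma_i^2$. For each $i$ some choice of signs gives
\[
\E|b|_2^2-\frac\nu6\,\E\tr b^4-\gamma_i^{-1}\sum_x\E|[b,x]|_2^2\ \ge\ \E|B'|_2^2-\frac\nu2-\gamma_i.
\]
Since $\E|b|_2^2\le(\E\tr b^4)^{1/2}$, along $\omega$ the fourth moments of $b$ are bounded, its commutators tend to zero, and $\|b\|_\omega^2\ge\nu/2$. The fourth moment bound shows, by truncation, that $b$ defines a vector of $L^2(\mathcal Q)$. This vector commutes with $P$, so it lies in $L^2(P'\cap\mathcal Q)$. But it is nonzero and orthogonal to all scalar valued functions, contrary to ergodicity.
\end{proof}

\section{Gaussian Approximation}

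Suppose a square integrable vector $V$ is coupled with a normalized Gaussian $g$ in the same space. The degree one term in the Hermite expansion of $\E[V\mid g]$ has the form $Ag$, and we call the operator $A$ the \emph{linear part} of the coupling. We have $\tr A=\E\langle V,g\rangle$ and $|A|_2^2=\E|Ag|^2\le\E|V|^2$. By polar decomposition, applying a fixed orthogonal map to $g$ makes $A\ge0$. This neither decreases $\tr A$ nor changes $I(V;g)$.

Part (a) below is a known dimensional form of Talagrand's inequality; compare \cite{BWO}.

\begin{lemma}\label{couple}
Work in a Euclidean space of dimension $D$.
\begin{enumerate}
\item[(a)] Let $G$ be a normalized Gaussian and $T$ a finitely valued random variable. The conditional laws of $G$ given $T$ have couplings with a normalized Gaussian whose linear parts $A_T\ge0$ satisfy $\E|A_T|_2^2\le1$ and $\E\tr A_T\ge e^{-I(T;G)/D}$.
\item[(b)] Let $\zeta$ be a finitely valued random unit vector, $g$ an independent normalized Gaussian, $s>0$, and $r=(\E|\E[\zeta\mid g+\sqrt s\zeta]|^2)^{1/2}$. Then $\zeta$ has a coupling with a normalized Gaussian $g_0$ such that $I(\zeta;g_0)\le Ds/2$ and whose linear part $B\ge0$ satisfies $\tr B\ge\sqrt s(1-r)$.
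\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $V$ have one of the conditional laws, and let $D\gamma$ be the differential entropy of $G$ minus that of $V$. For $\lambda=e^\gamma$ the vectors $\lambda V$ and $G$ have the same entropy, so $2\mathcal D(\lambda V)/D=\lambda^2\E|V|^2-1$. Applying \eqref{tal} to $\lambda V$ and expanding the square gives $\E\langle V,g\rangle\ge e^{-\gamma}$. The mean of $\gamma$ is $I(T;G)/D$, and Jensen's inequality finishes the proof.

(b) The relative density $f$ of $V=g+\sqrt s\zeta$ satisfies $\nabla\log f(V)=D\sqrt s\,\E[\zeta\mid V]$. By \eqref{tal} and \eqref{lsi} there is a coupling with $\E|V-g_0|^2\le sr^2$. Take $g_0$ conditionally independent of $\zeta$ given $V$. Then $\E\langle\zeta,g_0\rangle\ge\E\langle\zeta,V\rangle-\sqrt s\,r=\sqrt s(1-r)$, and $I(\zeta;g_0)\le I(\zeta;V)\le Ds/2$.
\end{proof}

In a model, a \emph{partition} $T$ is a sequence of functions of $\xi$. Its \emph{size} is $\lim_\omega D^{-1}\log\#T$, where $\#T$ is the number of values. We now build one nearly Gaussian element of $P$ by many small corrections. The scheme is modeled on successive encoding for sparse regression codes \cite{VST}, with Lemmas \ref{unpred} and \ref{avg} in place of an independent random codebook. Put
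\[
\rho(\eta)=\bigl(38\eta(1+|\log\eta|)\bigr)^{1/2}.
\]

\begin{lemma}\label{entry}
Let $C>2$ and $0<\eta<1$. If $d$ is large, the model of Lemma \ref{unpred} has the following property. For every partition $T^0$ of size at most $(C-2)d^2$ there are $y\in P$ and normalized Gaussians $G$ in $H$, coupled with $\xi$ and independent of $T^0$, such that $\|y-G\|_\omega\le\rho(\eta)$.
\end{lemma}

\begin{proof}
With $L$ from Lemma \ref{unpred}, set
\[
s=1/L,\quad t=\eta\sqrt s,\quad\theta=t\sqrt s,\quad J=\lceil2/t^2\rceil,\quad j_0=\lceil\theta^{-2}|\log\eta|\rceil,
\]
and $\Lambda=J\log(2C_0/t)+\log(3/\eta)$. None of these depends on $d$, so we may take $d^2\ge j_0\Lambda$. Put $\sigma_j=e^{-j\theta^2/2}$, and note that $t^2=\eta\theta$.

For $0\le j\le j_0$ we construct a partition $T$ refining $T^0$, of size at most $(C-2)d^2+j\Lambda$, a coupling of $T$ with a normalized Gaussian $G$ independent of $T^0$, an element $y\in P$, and an $H$-valued function $\hat y$ of $T$, such that
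\begin{equation}\label{ind}
I(T;G)\le\frac{Dj\theta^2}2,\qquad
\mathcal E:=\|G-\hat y\|_\omega^2+\|y-\hat y\|_\omega^2\le\sigma_j^2+18\eta j\theta^2.
\end{equation}
For $j=0$ take $T=T^0$ and $y=\hat y=0$. For $j=j_0$, make $G$ and $\xi$ conditionally independent given $T$; then $\|y-G\|_\omega^2\le2\mathcal E\le\rho(\eta)^2$. It remains to pass from $j<j_0$ to $j+1$.

\emph{Step 1: averaging.} Let $A=A_T$ be given by Lemma \ref{couple}(a), and put $A^\flat=\min(A,1/\eta)$. Then $\|A^\flat\|_\omega\le1$, and $\E\tr A^\flat\ge\sigma_j-\eta$ because $A-A^\flat\le\eta A^2$. Apply Lemma \ref{avg} to $A^\flat$ to get $O_1,\dots,O_J$. Round the $2J$ random unitaries to an operator norm $t/2$-net of $U_k$. This gives orthogonal maps $\hat O_\alpha$ within $t$ of $O_\alpha$ in operator norm, so
\begin{equation}\label{mixed}
\Bigl\|\frac1J\sum_\alpha\hat O_\alpha^*A^\flat\hat O_\alpha-(\tr A^\flat)1\Bigr\|_\omega\le3t.
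\end{equation}
Put $T^+=(T,\hat O_1,\dots,\hat O_J)$. Its size is at most $(C-1)d^2$.

\emph{Step 2: an unpredictable element.} Round each $z\in\mathcal Z$ to a point $\hat z$ of an $\eta$-net of the unit sphere of $H$ with at most $(3/\eta)^D$ points. Thus $\|z-\hat z\|_\omega\le\eta$. With independent normalized Gaussians $g_z$, let $W=(T^+,(g_z+\sqrt s\hat z)_{z\in\mathcal Z})$. Then
\[
\lim_\omega I(\xi;W)/D\le(C-1)d^2+Ld^2s/2\le Cd^2.
\]
Fix the $z$ supplied by Lemma \ref{unpred}. It satisfies $\|\E[\hat z\mid T^+,g_z+\sqrt s\hat z]\|_\omega\le2\eta$. Apply Lemma \ref{couple}(b) conditionally on each value of $T^+$. We obtain couplings of $\hat z$ with $g_0$, and functions $B\ge0$ and $r$ of $T^+$, such that
\begin{equation}\label{B}
|B|_2\le1,\qquad\tr B\ge\sqrt s(1-r),\qquad\lim_\omega\E r^2\le4\eta^2.
\end{equation}
The new partition is $T'=(T^+,\hat z)$. Its size exceeds that of $T$ by at most $\Lambda$.

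\emph{Step 3: the new coupling.} Let $(O,\hat O)$ be one of the $2J$ pairs $\pm(O_\alpha,\hat O_\alpha)$. Given $T^+$, draw $(\hat z,g_0)$ as in Step 2, and put
\[
g_1=\hat O\bigl(tg_0+\sqrt{1-t^2}\,g'\bigr)
\]
with a fresh normalized Gaussian $g'$. Then draw $G$ from $g_1$ by the coupling of Step 1 belonging to the value of $T$. Given $T^+$, the vector $g_1$ is a normalized Gaussian. Hence $(T,G)$ has its former law and $I(T^+;G\mid T)=0$. The second inequality in \eqref{lsi}, applied to the conditional laws of $g_0$, gives
\[
I(\hat z;G\mid T^+)\le I(\hat z;g_1\mid T^+)\le t^2I(\hat z;g_0\mid T^+)\le D\theta^2/2.
\]
By the chain rule, $T'$ satisfies the first part of \eqref{ind} for $j+1$.

\emph{Step 4: the gain.} Condition on $T^+$, and expand $\E[G\mid g_1]$ and $\E[\hat z\mid g_0]$ in Hermite polynomials. By Mehler's formula, the terms of degree $m$ contribute to the correlation with a factor $t^m$. Estimating the degrees $m\ge2$ by Cauchy--Schwarz, we get
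\begin{align*}
\E[\langle G-\hat y,\hat O\hat z\rangle\mid T^+]\ge{}&\bigl\langle\E[G\mid T]-\hat y,\ \hat O\,\E[\hat z\mid T^+]\bigr\rangle\\
&+t\tr(\hat O^*A\hat OB)-t^2\,\E[|G|_2^2\mid T]^{1/2}.
\end{align*}
Average over the $2J$ choices. The first term cancels because of the signs. In the second, $B\ge0$ does not depend on the choice, and $A\ge A^\flat$. So by \eqref{mixed} and \eqref{B}, the average of $\lim_\omega\E\langle G-\hat y,\hat O\hat z\rangle$ is at least
\[
t\lim_\omega\E[\tr A^\flat\tr B]-4t^2\ \ge\ \theta(\sigma_j-3\eta)-4t^2=\theta(\sigma_j-7\eta).
\]
Put $y'=y+\theta\sigma_jOz\in P$ and $\hat y'=\hat y+\theta\sigma_j\hat O\hat z$. We have $\|Oz-\hat O\hat z\|_\omega\le t+\eta\le2\eta$, and the cross term in $\|y'-\hat y'\|_\omega^2$ also cancels on averaging the signs. Thus, for at least one of the $2J$ choices, the new value of $\mathcal E$ is at most
\[
\mathcal E-2\theta^2\sigma_j(\sigma_j-7\eta)+\theta^2\sigma_j^2+4\eta^2\theta^2\ \le\ \mathcal E-\theta^2\sigma_j^2+18\eta\theta^2.
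\]
Since $(1-\theta^2)\sigma_j^2\le\sigma_{j+1}^2$, this proves \eqref{ind} for $j+1$.
\end{proof}

The auxiliary partitions in this proof are large, but they can be discarded once $y$ has been found. Remembering only an approximation to $y$ costs little, and this lets us fill all the entries of several $d\times d$ matrices.

\begin{lemma}\label{perturb}
Let $Y_0\subset N$ be an $n$-tuple and $0<\epsilon<\sigma\le1$. There is an $n$-tuple $S$ of selfadjoint polynomials in $X$, each of norm at most $2$, such that
\[
\K_\epsilon(Y\cup F)\ge n\log\frac\sigma{9\epsilon}
\]
for all $Y,F\subset N$ with $|Y-Y_0-\sigma S|_2\le\epsilon$.
\end{lemma}

\begin{proof}
Choose $\eta$ with $\sqrt{2n}(\rho(\eta)+2\eta)+2\eta<\epsilon$. Put $R_0=3+|Y_0|_2$ and $C=2+2n\log(1+2R_0/\eta)$. Take $d$ and the model of $P$ from Lemma \ref{entry}, and the induced model of $N=M_d\otimes P$. A tilde denotes rounding to an $\eta$-net of the ball of radius $R_0$; in dimension $D'$ we use a net with at most $(1+2R_0/\eta)^{D'}$ points.

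Start with $T^0=\tilde Y_0$. For $e=1,\dots,nd^2$, apply Lemma \ref{entry} to $T^{e-1}$ to get $y_e$ and $G_e$, and put $T^e=(T^{e-1},\tilde y_e)$. All these partitions have size at most $(C-2)d^2$. Also $|y_e|_2\le2$, so $\|y_e-\tilde y_e\|_\omega\le\eta$. Keep only the joint law of $(T^e,G_e)$ for each $e$. Given $\xi$, draw the $G_e$ independently from their conditional laws given $T^e$. Then $G_e$ is independent of $T^{e-1}$, and conditionally independent of $G_1,\dots,G_{e-1}$ given $T^{e-1}$. Hence $\tilde Y_0,G_1,\dots,G_{nd^2}$ are independent, and $\|y_e-G_e\|_\omega\le\rho(\eta)+2\eta$.

Arrange the $y_e$ in $n$ matrices of size $d\times d$, multiply by $\sqrt{2/d}$, and take selfadjoint parts. This gives an $n$-tuple $S\subset N$. The same operations on the $G_e$ give an $n$-tuple $\mathbf G$ of independent standard GUE matrices of size $dk_i$, and $\|S-\mathbf G\|_\omega\le\sqrt{2n}(\rho(\eta)+2\eta)$. Truncation to $[-2,2]$ is $1$-Lipschitz, and by Wigner's theorem it moves $\mathbf G$ by zero in $\|\cdot\|_\omega$. So we may assume that the entries of $S$ have norm at most $2$. By Kaplansky's theorem we may take them to be polynomials in $X$, at a further cost of $\eta$. For $Y$ as in the statement we now have
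\[
\|Y-\tilde Y_0-\sigma\mathbf G\|_\omega<2\epsilon.
\]

Fix $m$, and represent $Y\cup F$ by selfadjoint matrices with the same norm bounds. For $\omega$-almost all $i$, with probability at least $1/2$ these matrices lie in $\Gamma(Y\cup F;m,dk_i)$ and satisfy $|Y-\tilde Y_0-\sigma\mathbf G|_2<4\epsilon$. Let $D'=n(dk_i)^2$. The density of $\mathbf G$ is at most $(D'/2\pi)^{D'/2}$, and the unit ball of $\mathbb R^{D'}$ has volume at most $(2\pi e/D')^{D'/2}$. By independence, $\tilde Y_0+\sigma\mathbf G$ falls in a given ball of radius $5\epsilon$ with probability at most $(9\epsilon/\sigma)^{D'}$. Hence $K_\epsilon(\Gamma(Y\cup F;m,dk_i))\ge\frac12(\sigma/9\epsilon)^{D'}$.
\end{proof}

We finish with a category argument. Related passages to a weakly dense $C^*$-algebra and to generic generators occur in \cite{Jprop} and \cite{Ogen}, respectively.

\begin{theorem}\label{generic}
Suppose $N=X''$ is a $\II$ factor which is not strongly $1$-bounded, and $n\ge1$. For all $Y$ in a norm dense $G_\delta$ set of selfadjoint $n$-tuples in the unital $C^*$-algebra generated by $X$, we have $\delta_0(Y)=n$ and $\delta_0(Y\cup F)\ge n$ for every $F\subset N$.
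\end{theorem}

\begin{proof}
Let $\mathcal O_j$ be the interior of the set of $Y$ for which some $\epsilon<1/j$ satisfies
\begin{equation}\label{scale}
\K_\epsilon(Y\cup F)\ge n(1-1/j)|\log\epsilon|\quad\text{for all }F\subset N.
\end{equation}
Lemma \ref{perturb}, with $\sigma$ small and $\epsilon=(\sigma/9)^j$, shows that $\mathcal O_j$ is dense. Now apply Baire's theorem and the bound $\delta_0(Y)\le n$.
\end{proof}

\section{The Inequality}

From now on $X$ is arbitrary. We first bound the unitary orbits of its microstates from below.

\begin{lemma}\label{orbit}
Let $\beta=\beta(X'')$ and $t>0$. There are $c>0$ and $m_0$ such that, for all $k$, all $\xi\in\Gamma(X;m_0,k)$ and $0<\epsilon<1$, the unitary orbit of $\xi$ contains at least $(c\,\epsilon^{-(1-\beta-t)})^{k^2}$ points at mutual distances at least $\epsilon$.
\end{lemma}

\begin{proof}
Let $N=X''$ and $\Delta=\sum_{x\in X}(x\otimes1-1\otimes x)^2\in N\bar\otimes N^{op}$. Its kernel consists of the central vectors of $L^2(N)\otimes L^2(N)$, that is, of the Hilbert--Schmidt operators commuting with $N$. These live on the matrix summands of $N$, and in each $M_{n_j}\otimes M_{n_j}^{op}$ the kernel projection has rank one. So the kernel projection has trace $\beta$. Choose $0<\kappa<1$ such that the spectral measure of $\Delta$ gives $[0,\kappa^2]$ mass less than $\beta+t$.

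The moments of the operator $\sum_j(\operatorname{ad}\xi_j)^2$ on $M_k$ approach those of $\Delta$ as $m_0\to\infty$, uniformly in $k$ and $\xi$. This operator preserves $M_k^{sa}$. So for large $m_0$ its spectral subspace $E\subset M_k^{sa}$ for $[0,\kappa^2]$ has real dimension at most $(\beta+t)k^2$. For selfadjoint $a$ we have $\operatorname{dist}(a,E)\le|[a,\xi]|_2/\kappa$.

Let $S=\{u\in U_k:|[u,\xi]|_2<\epsilon\}$. By (F4), $S$ splits into at most $(4C_0)^{k^2}$ pieces of $|\cdot|_\infty$-diameter at most $1/2$. Fix $u_0$ in a piece, and for $u$ in that piece put $a=\operatorname{Im}(u_0^*u)$. Then $|a|_\infty\le1/2$, and $u=u_0(\sqrt{1-a^2}+\sqrt{-1}\,a)$ is a $2$-Lipschitz function of $a$. Moreover $a$ is within $2\epsilon/\kappa$ of the unit ball of $E$. So each piece is a union of at most $(3/\epsilon)^{(\beta+t)k^2}$ sets of $|\cdot|_2$-diameter at most $12\epsilon/\kappa$. By (F4), $S$ has Haar measure at most $(c^{-1}\epsilon^{1-\beta-t})^{k^2}$, with $c$ depending only on $X$ and $t$. Finally, if $\{u_l\xi u_l^*\}$ is a maximal $\epsilon$-separated subset of the orbit, the sets $u_lS$ cover $U_k$.
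\end{proof}

\begin{gi}
For all $X,Y,Z$ in a tracial von Neumann algebra,
\[
\delta_0(X\cup Y\cup Z)\le\delta_0(X\cup Y)+\delta_0(X\cup Z)-\bigl(1-\beta(X'')\bigr).
\]
\end{gi}

\begin{proof}
We adapt the counting in the first half of \cite[Lemma 3.2]{Jineq}. We may assume that $X\cup Y\cup Z$ has approximants. Take $t,c,m_0$ as in Lemma \ref{orbit}, $m\ge m_0$ and $\epsilon<1/6$. A minimal $\epsilon$-cover of $\Gamma(X\cup Y;m,k)$ divides $\Gamma(X\cup Y\cup Z;m,k)$ into parts. In a nonempty part choose a maximal family $(\xi_j,\upsilon_j,\zeta_j)_{j=1}^J$ with the $\zeta_j$ $2\epsilon$-separated. The part is then covered by $J$ balls of radius $3\epsilon$.

Choose unitaries $u_1,\dots,u_L$ such that the $u_l\xi_1u_l^*$ are $6\epsilon$-separated, with $L\ge(c(6\epsilon)^{-(1-\beta-t)})^{k^2}$. Every $\xi_j$ is within $2\epsilon$ of $\xi_1$. So the $JL$ points $u_l(\xi_j,\zeta_j)u_l^*$ of $\Gamma(X\cup Z;m,k)$ are $2\epsilon$-separated, and $JL\le K_\epsilon(\Gamma(X\cup Z;m,k))$. Summing over the parts and passing to the limit gives
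\[
\K_{3\epsilon}(X\cup Y\cup Z)\le\K_\epsilon(X\cup Y)+\K_\epsilon(X\cup Z)-(1-\beta-t)|\log6\epsilon|-\log c.
\]
Divide by $|\log\epsilon|$, and let $\epsilon\to0$ and then $t\to0$.
\end{proof}

For diffuse $X''$ this inequality can also be obtained from \eqref{jung} by the approximation argument of \cite[Corollary 4.3]{Jineq}. To handle centers in the characterization we need one more estimate.

\begin{lemma}\label{sum}
Suppose $X$ has approximants and $p_1,\dots,p_J$ are nonzero central projections of $X''$ with sum $1$. Put $\lambda_j=\varphi(p_j)$, and compute $\delta_0(p_jX)$ in $p_jX''$ with its normalized trace. Then each $p_jX$ has approximants, and
\[
\lambda_1^2\,\delta_0(p_1X)\le\delta_0(X)\le1+\sum_j\lambda_j^2\bigl(\delta_0(p_jX)-1\bigr).
\]
\end{lemma}

\begin{proof}
For each $k$ fix integers $k_j$ with sum $k$ and $k_j/k\to\lambda_j$. Given $m$ and $\epsilon$, every sufficiently accurate microstate for $X$ of large size $k$ is within $\epsilon$ of a unitary conjugate of a point of $\bigoplus_j\Gamma(p_jX;m,k_j)$. To see this, take an ultraproduct of putative counterexamples and lift the $p_j$ to orthogonal projections of ranks $k_j$. In particular each $p_jX$ has approximants.

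The set of direct sums is invariant under $\prod_jU_{k_j}$. Multiplying separated sets in this subgroup and in the quotient, (F4) shows that $U_k/\prod_jU_{k_j}$ has an operator norm $\epsilon$-net with at most $C_1^{k^2}\epsilon^{-(k^2-\sum k_j^2)}$ points. Hence, for constants $C_1,C_2$ independent of $\epsilon$,
\[
\K_{C_2\epsilon}(X)\le\log C_1+\Bigl(1-\sum\lambda_j^2\Bigr)|\log\epsilon|+\sum\lambda_j^2\,\K_\epsilon(p_jX).
\]
This gives the upper bound. For the lower bound, take direct sums of arbitrary microstates for $p_1X$ with one fixed microstate for $(1-p_1)X$ of proportional size. This multiplies distances by a factor tending to $\sqrt{\lambda_1}$.
\end{proof}

\begin{theorem}\label{main}
For a finitely generated tracial von Neumann algebra $N$ with approximants, the following are equivalent.
\begin{enumerate}
\item[(a)] Every $\II$ factor which is a direct summand of $N$ is strongly $1$-bounded.
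\item[(b)] Whenever $X''=N$ and $Y,Z$ lie in a tracial von Neumann algebra containing $N$,
\[
\delta_0(X\cup Y\cup Z)\le\delta_0(X\cup Y)+\delta_0(X\cup Z)-\delta_0(X).
\]
\item[(c)] $\delta_0(X)=1-\beta(N)$ whenever $X''=N$.
\item[(d)] $\sup\{\delta_0(X):X''=N\}<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X''=N$. Lemma \ref{orbit} gives $\delta_0(X)\ge1-\beta(N)$ in all cases.

(a)$\Rightarrow$(c). Let $p_1,p_2,\dots$ be the minimal central projections, $p_0=1-\sum_{j\ge1}p_j$, and $q_J=\sum_{j>J}p_j$. Apply Lemma \ref{sum} to the nonzero projections among $p_0,\dots,p_J,q_J$. By (F3), $p_0$ and the $\II$ summands contribute at most $0$ to the sum. By (F2), a summand $M_{n_j}$ contributes $-\varphi(p_j)^2/n_j^2$. The projection $q_J$ contributes at most $\varphi(q_J)^2\#X$. Letting $J\to\infty$ gives $\delta_0(X)\le1-\beta(N)$.

(c)$\Rightarrow$(d) is trivial, and (c)$\Rightarrow$(b) is the general inequality.

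(d)$\Rightarrow$(a). Suppose the summand $pN$ is a $\II$ factor which is not strongly $1$-bounded. For any $n$, Theorem \ref{generic} gives $Y\subset pN$ with $\delta_0(pX\cup Y)\ge n$ in $pN$. Then $X\cup Y$ generates $N$, and $\delta_0(X\cup Y)\ge\varphi(p)^2n$ by Lemma \ref{sum}.

(b)$\Rightarrow$(c). Write $N=N_0\oplus N_1$ with $N_0$ diffuse and $N_1$ atomic. Let $\tilde N=(N_0\bar\otimes L^\infty[0,1])\oplus N_1$ and $y=(1\otimes\iota)\oplus0$, where $\iota(t)=t$. Then $X\cup\{y\}$ generates $\tilde N$. This algebra has approximants, has no $\II$ factor summand, and satisfies $\beta(\tilde N)=\beta(N)$. By (a)$\Rightarrow$(c), $\delta_0(X\cup\{y\})=1-\beta(N)$. Taking $Y=Z=\{y\}$ in (b) gives $\delta_0(X)\le1-\beta(N)$.
\end{proof}

\begin{remark}
The choice $Y=Z=\{y\}$ in the last paragraph gives equality in the general inequality. So the constant $1-\beta(X'')$ cannot be increased for any $X$ with approximants.
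\end{remark}

\section{Four Corollaries}

The first corollary determines the range of \cite[Corollary 4.2]{Jineq}.

\begin{corollary}
For $N$ as in Theorem \ref{main}, condition (a) holds if and only if $\delta_0(X\cup Y)=\delta_0(Z\cup Y)$ whenever $X''=Z''=N$ and $Y$ lies in a tracial von Neumann algebra containing $N$.
\end{corollary}

\begin{proof}
Under (a) we have $\delta_0(X\cup Z)=\delta_0(X)$, so (b) and (F1) give $\delta_0(X\cup Y\cup Z)=\delta_0(X\cup Y)$. Now exchange $X$ and $Z$. For the converse take $Y$ empty and use (d).
\end{proof}

One might hope to save \eqref{jung} by requiring $Y,Z\subset X''$, so that $\delta_0$ is monotone on all the sets involved. This does not help.

\begin{corollary}
Let $N$ be a finitely generated $\II$ factor which is not strongly $1$-bounded. For every $K$ there are $X,Y,Z\subset N$ with $X''=N$ and
\[
\delta_0(X\cup Y\cup Z)\ge\delta_0(X\cup Y)+\delta_0(X\cup Z)-\delta_0(X)+K.
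\]
\end{corollary}

\begin{proof}
Let $X_0$ be a generating $q$-tuple, let $n\ge1$, and fix a cutoff $R>1$ for $X_0$. We construct an $n$-tuple $A_j$ and a $2n$-tuple $B_j$ of selfadjoint polynomials in $X_0$, and numbers $r_j>0$, starting from $A_0=0$, $B_0=0$, $r_0=1$. At stage $j$ put $\sigma=r_{j-1}/(8n)$ and $\epsilon_j=(\sigma/9)^j$. Add the perturbation $\sigma S$ of Lemma \ref{perturb} to $A_{j-1}$ if $j$ is odd, and to $B_{j-1}$ if $j$ is even, leaving the other tuple unchanged. Then choose $r_j\le\epsilon_j$ so that the polynomial maps $A_j,B_j$ are $r_j^{-1}$-Lipschitz for $|\cdot|_2$ on matrix tuples bounded by $R$.

The norm limits $A,B$ exist, have entries of norm at most $1$, and are within $r_j$ of $A_j,B_j$ in $|\cdot|_2$. Put $X=X_0\cup A$, and split $B$ into $n$-tuples $Y$ and $Z$. As in \eqref{scale}, the odd stages give $\delta_0(X)\ge n$ and the even stages give $\delta_0(X\cup Y\cup Z)\ge2n$.

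Now let $r_j<\epsilon\le r_{j-1}$. One of $A,B$ was not changed at stage $j$, so it is at distance less than $\epsilon$ from an $\epsilon^{-1}$-Lipschitz polynomial in $X_0$. The same holds for sufficiently accurate microstates. To cover the microstates of $X\cup Y$ at a scale comparable to $\epsilon$, it therefore suffices to specify the $X_0$-coordinates to within $\epsilon^2$ and $n$ further coordinates to within $\epsilon$. So $\delta_0(X\cup Y)\le2q+n$, and likewise $\delta_0(X\cup Z)\le2q+n$. Take $n\ge K+4q$.
\end{proof}

The last two corollaries each use a recent preprint. The first needs \cite[Theorem 1.2]{Ogen}: every $\II$ factor with separable predual is generated by two selfadjoint elements.

\begin{corollary}
Let $N$ be a $\II$ factor with separable predual and with approximants. Then $\{\delta_0(X):X''=N\}$ equals $\{1\}$ if $N$ is strongly $1$-bounded, and equals $[1,\infty)$ otherwise.
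\end{corollary}

\begin{proof}
The first case is contained in Theorem \ref{main}, and all values are at least $1$. Fix a hyperfinite $\II$ subfactor $\mathcal R=X_1''$ of $N$. Suppose $X_1\subset F\subset\mathcal R$, that $p\le p'$ are projections in $\mathcal R$, and that $W$ is a selfadjoint $n$-tuple with $W=p'Wp'$ and $pWp=0$. Then
\begin{equation}\label{corner}
\delta_0(F\cup W)\le1+n\bigl(\varphi(p')^2-\varphi(p)^2\bigr).
\end{equation}
Indeed, by (F1) we may assume $p,p'\in F$. By (F2), up to conjugation and an arbitrarily small error, a microstate has fixed $F$-coordinates, and its other $n$ coordinates lie in a fixed subspace of dimension $(\varphi(p')^2-\varphi(p)^2+o(1))k^2$. By (F4) the conjugation contributes at most $1$.

\emph{The value $1$ occurs.} Choose orthogonal projections $p_j\in\mathcal R$ of trace $2^{-j}$, and pairs $g_j$ of selfadjoint contractions generating $p_jNp_j$. Each $g_j$ generates $N$ together with $\mathcal R$. Choose $\eta_j>0$ such that $g_1$ is within $1/j$ of $(\mathcal R\cup y)''$ for every pair $y$ of selfadjoint contractions with $|y-g_j|_2\le\eta_j$.

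Consider pairs $f_l=p_lf_lp_l$ of selfadjoint polynomials with coefficients in $\mathcal R$ which send pairs of selfadjoint contractions to such pairs. By Kaplansky's theorem, applied to the image of the full free product $\mathcal R*C[-1,1]*C[-1,1]$, we can make $f_l(g_{l+1})$ as close to $g_l$ as we wish. Choose the $f_l$ successively so that
\[
|f_j\circ\dots\circ f_l(g_{l+1})-f_j\circ\dots\circ f_{l-1}(g_l)|_2\le2^{-l}\eta_j\qquad(j\le l).
\]
The limits $y_j=\lim_lf_j\circ\dots\circ f_l(g_{l+1})$ lie in $p_jNp_j$ and satisfy $|y_j-g_j|_2\le\eta_j$ and $y_j=f_j(y_{j+1})$. Put $w_l=\sum_{j\ge l}y_j$. Then $X_0=X_1\cup w_1$ generates $N$. For each $l$, the pair $w_1$ lies in the algebra generated by $w_l$ and a finite set $F$ with $X_1\subset F\subset\mathcal R$. By (F1) and \eqref{corner}, $\delta_0(X_0)\le\delta_0(F\cup w_l)\le1+2\cdot4^{1-l}$. So $\delta_0(X_0)=1$.

\emph{All larger values occur} if $N$ is not strongly $1$-bounded. Take an $n$-tuple $Y$ from Theorem \ref{generic}, and increasing projections $e_t\in\mathcal R$ with $\varphi(e_t)=t$. The function $\psi(t)=\delta_0(X_0\cup e_tYe_t)$ satisfies $\psi(0)=1$ and $\psi(1)\ge n$. For $t<t'$ put $W=e_{t'}Ye_{t'}-e_tYe_t$. By (F1), the general inequality over $X_1$, and \eqref{corner},
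\[
|\psi(t')-\psi(t)|\le\delta_0(X_1\cup W)-1\le n(t'^2-t^2).
\]
So $\psi$ is continuous and takes every value in $[1,n]$.
\end{proof}

Finally, let $\beta_1^{(2)}(N)$ be the first $L^2$-Betti number of Connes and Shlyakhtenko \cite{CS}. By \cite[Proposition 6.1]{HKSY}, it is infinite for a $\II$ factor having a generating set with $\delta_0>1$. Combining this with Theorem \ref{generic} gives:

\begin{corollary}
A finitely generated $\II$ factor with $\beta_1^{(2)}(N)<\infty$ is strongly $1$-bounded.
\end{corollary}

\end{document}
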